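\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Non-Uniqueness of Smooth Internal Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that smooth solutions of the Euler equations for two superposed
ideal fluids, under a rigid lid and without surface tension, are not
determined by their initial data and the applied pressure gradient. For
any depths and any stable pair of densities, there is a horizontal
pressure gradient, uniform in space, smooth in time and arbitrarily
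small, to which the fluids at rest can respond in different ways. The
interface may stay flat, or periodic waves may appear on it and later
disappear. Both flows are irrotational and infinitely differentiable up
to the interface, for all times. The waves are made of infinitely many
pulses at the threshold of the Kelvin--Helmholtz instability. Each pulse
acts as a mirror, in the time variable, for one longer wave.

\vspace{5mm}
Nous montrons que les solutions r\'eguli\`eres des \'equations d'Euler
pour deux fluides parfaits superpos\'es, sous un toit rigide et sans
tension de surface, ne sont pas d\'etermin\'ees par leur donn\'ee
initiale et le gradient de pression impos\'e. Pour toute stratification
stable, il existe un gradient de pression uniforme en espace, r\'egulier
en temps et arbitrairement petit, sous l'effet duquel l'interface,
initialement au repos, peut rester plane ou se couvrir d'ondes de
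classe $C^\infty$.
\end{abstract}

\section{Introduction}

\subsection{General Setting}

Bona, Lannes and Saut \cite{BLS} derived a large family of models for
interfacial waves and proved that the two-layer Euler system is
consistent with them. They left convergence aside, and identified the
main obstacle: without surface tension, it was unclear in what sense the
Euler system itself has a well-posed initial-value problem. They also
suggested that some form of stability might survive the
Kelvin--Helmholtz instability.

Two of Hadamard's three requirements are known to fail outside the
analytic class. Analytic data give a unique local analytic solution
\cite{SSBF,SS}, but the problem is unstable in Sobolev spaces
\cite{Eb,ITT}. Moreover, a sufficiently regular planar interface along
which the velocity jump does not vanish must be analytic
\cite{Le,KL,Wu}, so that general smooth data have no solution; see the
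survey \cite{BL}. Surface tension restores well-posedness
\cite{ITT,Am}. Lannes \cite{L1} showed that a very small amount of it is
enough to justify asymptotic models (see also \cite{Pa}).

The third requirement is uniqueness. It is the one that ill-posed
problems usually keep, as the Cauchy problem for the Laplace equation
does, and it is the minimum needed to speak of \emph{the} flow that a
model approximates. We prove that it fails for $C^\infty$ solutions,
arbitrarily close to the stably stratified state of rest, in a channel
driven by a spatially uniform pressure gradient. This is the classical
setting of unsteady Kelvin--Helmholtz flow \cite{Ke,Th}.

Non-uniqueness is well documented for rough ideal flows. Weak solutions
can have compact support in time \cite{Sc,Sh,DS}, and flat vortex sheets
or unstably stratified interfaces can open into turbulent mixing zones
\cite{Sz,GKS}. Planar examples with unbounded vorticity appear in the
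recent preprints \cite{Choi,Coi}. All of these use singular velocity
fields. In the smooth category, the closest results are the
counterexamples to unique continuation for linear equations with
specially built coefficients \cite{Pl,AB}, and M\'etivier's examples
\cite{Me} of nonlinear analytic systems for which Holmgren's theorem
fails. Here the equations are given, and the only freedom is one
function of time. In particular, the spatial structure of the waves is
present neither in the data nor in the driving. We know of no earlier
example of non-uniqueness for smooth interfaces between two
incompressible fluids.

Several ingredients of the proof have a history. Feeding long waves from
ever shorter ones is the idea behind the weak solutions of \cite{Sh,Ch}.
The pulses are weakly nonlinear waves at the marginal wavenumber, a
regime studied formally in \cite{Dr,NS}. Total reflection by a bound
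state is the resonance effect of Fano \cite{Fa}. Accidental resonances
are avoided by an averaging argument of Wegner's type \cite{We}, and the
last equations are solved by maximizing a reduced action, as in
\cite{Mo}.

The paper is organized as follows. In the rest of the Introduction, the
Euler system is reduced to one equation for the interface and the
results are stated. The driving and the pulses are built in Section
\ref{s2}. Section \ref{s3} treats the linearized problem, and Section
\ref{s4} the nonlinear one. The proof of Proposition \ref{pan} is
postponed to Appendix \ref{app}.

The driving that we use is small but not zero, and it is not analytic in
time. Whether smooth solutions of the undriven problem are unique is not
decided here.

\medskip
\centerline{\it Notation}

We write $\T=\R/2\pi\mathbb Z$ and $e_l=e^{ilx}$. The Fourier
coefficients of $u(t,x)$ are $u_l(t)$, and $\langle u\rangle$ is its
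mean in $x$. For functions of time, $(u,v)=\int u\bar v\,dt$ and
$\|u\|^2=(u,u)$. If $Z$ is an interval, $sZ$ is the interval with the
same center and $s$ times the length. The positive constants $C$ and $c$
depend only on the depths and the densities, unless a subscript
indicates otherwise.

\subsection{The Equations}

The fluids fill the channel $-d_2<z<d_1$. Fluid 1, of density
$\rho_1>0$, lies above the interface $z=\zeta(t,x)$, and fluid 2, of
density $\rho_2>\rho_1$, lies below it. In fluid $\alpha$,
\begin{equation}\label{euler}
\rho_\alpha(\dt{\bf u}+{\bf u}\cdot\nabla{\bf u})+\nabla p
=-\rho_\alpha g\,{\bf e}_z,\qquad
\operatorname{div}{\bf u}=\operatorname{curl}{\bf u}=0 .
\end{equation}
The walls are impermeable, the interface moves with the normal velocity
of each fluid, and $p$ is continuous across it. Given a function $P(t)$,
the flow is \emph{driven by the pressure gradient} $-P'(t)$ if
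\begin{equation}\label{per}
\zeta,\quad{\bf u}\quad\mbox{and}\quad p+P'(t)x\quad
\mbox{are $2\pi$-periodic in }x .
\end{equation}
A solution is \emph{smooth} if $\zeta\in C^\infty(\R\times\T)$ and
${\bf u},p$ are $C^\infty$ in space and time up to the boundary of each
fluid. For every smooth $P$, there is the \emph{flat solution}
\begin{equation}\label{flat}
\zeta=0,\qquad{\bf u}=(P(t)/\rho_\alpha,0),\qquad
p=-P'(t)x-\rho_\alpha gz .
\end{equation}
The choice of the period only fixes the unit of length. We take
$\langle\zeta\rangle=0$, and choose the units of mass and time so that
$\rho_1+\rho_2=1$ and $g(\rho_2-\rho_1)=1$.

\subsection{Transformation of the Equations}

Let $w=(\rho_1^{-1}-\rho_2^{-1})P$ be the shear in \eqref{flat}. After
the change of coordinate $x\mapsto x-2\int_0^tP$, the two background
velocities become $U_1=\rho_2w$ and $U_2=-\rho_1w$. Set
$D_\alpha=\dt+U_\alpha\dx$ and $s_\alpha=(-1)^\alpha$.

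We add the gradient of a periodic harmonic function to the velocity
\eqref{flat} in each layer, and denote the trace of this function at the
interface by $\psi_\alpha$. Let $G_\alpha[\zeta]\geq0$ be the
Dirichlet--Neumann operator of layer $\alpha$; it is invertible on
functions with zero mean. The kinematic conditions give
$\psi_\alpha=s_\alpha G_\alpha[\zeta]^{-1}D_\alpha\zeta$. By
Bernoulli's law, the pressure jump is, up to an arbitrary function of
time,
\begin{equation}\label{jump}
-\sum_{\alpha}s_\alpha\rho_\alpha\Big(D_\alpha\psi_\alpha+g\zeta
+\frac12(\dx\psi_\alpha)^2
-\frac{(D_\alpha\zeta+\dx\zeta\,\dx\psi_\alpha)^2}{2(1+(\dx\zeta)^2)}\Big).
\end{equation}
Let $F(\zeta)$ be \eqref{jump} minus its mean. Every smooth solution of
\begin{equation}\label{F}
F(\zeta)=0
\end{equation}
that stays away from the walls thus yields a smooth solution of
\eqref{euler}--\eqref{per}. The formula for the shape derivative of
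$G_\alpha$ (see \cite[Ch.~3]{L2}) shows that $F$ is the
Euler--Lagrange expression of the action
\begin{equation}\label{action}
S(\zeta)=\frac12\int\Big\langle\sum_\alpha\rho_\alpha\,
D_\alpha\zeta\;G_\alpha[\zeta]^{-1}D_\alpha\zeta-\zeta^2\Big\rangle dt .
\end{equation}

The linearization $L$ of $F$ at $\zeta=0$ acts on the mode $l\geq1$ as
\begin{equation}\label{lin}
L_l=\mu_lH_l,\qquad H_l=-(\dt+i\beta_lw)^2+V_l(t),\qquad
V_l=\kappa_l^2w^2-\omega_l^2,
\end{equation}
where, with $m_\alpha=\rho_\alpha\coth(ld_\alpha)$,
$$
\omega_l^2=\frac1{\mu_l}=\frac l{m_1+m_2},\qquad
\kappa_l^2=\frac{l^2m_1m_2}{(m_1+m_2)^2},\qquad
\beta_l=l\,\frac{m_1\rho_2-m_2\rho_1}{m_1+m_2}.
$$
Up to errors $O(e^{-cl})$, one has $\omega_l^2=l$,
$\kappa_l^2=\rho_1\rho_2l^2$ and $\beta_l=0$. The mode $l$ oscillates
when $V_l<0$ and is subject to the Kelvin--Helmholtz instability when
$V_l>0$.

\subsection{Principal Results}

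\begin{theorem}\label{main}
Let $0<\rho_1<\rho_2$ and $d_1,d_2,g>0$. For all $T,\eps>0$ and
$N\in\mathbb N$, there exist a function $P\in C^\infty(\R)$, supported
in $[0,T]$, and a smooth solution of \eqref{euler}--\eqref{per}, defined
for all $t\in\R$, such that
\begin{itemize}
\item[i.] $\zeta=0$ and ${\bf u}=0$ for $t\leq0$ and for $t\geq T$;
\item[ii.] $\zeta(t,\cdot)$ is not constant, for a sequence of times
$t$ decreasing to $0$;
\item[iii.] $|P|_{C^N(\R)}+|\zeta|_{C^N(\R\times\T)}\leq\eps$.
\end{itemize}
\end{theorem}

This solution, its horizontal translates and the flat solution
\eqref{flat} have the same past and the same driving. The Cauchy problem
with data at rest therefore has a continuum of smooth solutions on every
interval $[0,t]$. The conclusion does not depend on how the channel is
driven.

\begin{corollary}\label{cor}
Smooth periodic solutions starting from rest also fail to be unique if,
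instead of the pressure gradient, one prescribes
\begin{itemize}
\item[i.] a suitable smooth volume flux through the channel, or
\item[ii.] zero flux and a suitable smooth horizontal component of
gravity, uniform in space.
\end{itemize}
In both cases, the driving can be taken arbitrarily small and compactly
supported in time.
\end{corollary}

\begin{proof}
Let $\Phi(t)$ be the flux of the solution of Theorem \ref{main}. The
flat solution with $P$ replaced by $\Phi/(d_1/\rho_1+d_2/\rho_2)$ has
the same flux, which proves i. For ii, observe these two flows in the
frame moving at the speed $\Phi/(d_1+d_2)$.
\end{proof}

\begin{remark}
Adding a passive horizontal variable gives the same results for
two-dimensional interfaces.
\end{remark}

\begin{remark}
It follows that no estimate, not even a logarithmic one under a priori
bounds on all derivatives, can control the distance between two such
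flows by the distance between their data and drivings. This does not
prevent an asymptotic model from being accurate up to a small positive
error, because the waves built here are very small.
\end{remark}

Here is the mechanism. Time is divided into stages that accumulate at
both ends of an interval. During each stage, the shear is held near the
value at which a very large wavenumber $K$ is marginally stable. Slight
dips of the shear then trap short-lived pulses of wavenumber $K$. To
correct the sum of these pulses into an exact solution that is flat at
$t=0$, one must prevent the errors made in one stage from reaching the
earlier stages, where the solution is much smaller. The table shows how
this is done in a stage of level $j$.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Modes & Stopped by\\
\hline
$l>2^j$ & a burst of shear at each end of the stage\\
$l\leq2^j$ & one pulse, which couples $l$ to a bound state of the mode $K+l$\\
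\hline
\end{tabular}
\end{center}

The second line is where the nonlinearity is essential. The linearized
equations \eqref{lin} are ordinary differential equations, and have the
uniqueness property.

\section{Construction of the Shear and of the Pulses}\label{s2}

\subsection{Expansion of the Operator $F$}

Let $m(l)=\exp(\log^{9/8}(e+|l|))$. This weight grows faster than any
power of $l$, and it is submultiplicative because its logarithm is
concave and increasing in $|l|$. For a compact interval $I$, the
functions with continuous Fourier coefficients and finite norm
$$
|u|_{\mathcal A(I)}=\sum_lm(l)\sup_I|u_l|
$$
therefore form a Banach algebra. We denote by $X(I)$ and $Y(I)$ the
spaces of functions with zero mean in $x$, normed by
$$
|u|_{X(I)}=\sum_{a+b\leq2}|\dt^a\dx^bu|_{\mathcal A(I)},\qquad
|u|_{Y(I)}=|\dx u|_{\mathcal A(I)} .
$$

\begin{proposition}\label{pan}
If $|w|_{C^1(I)}\leq1$, then $F$ is analytic and bounded from a ball
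centered at the origin of the complex space $X(I)$ into $Y(I)$. The
radius and the bound do not depend on $I$ or $w$.
\end{proposition}

We write
$F(\zeta)=L\zeta+F_2(\zeta,\zeta)+F_3(\zeta,\zeta,\zeta)+\cdots$ with
symmetric multilinear terms. These terms are local in time and commute
with translations in $x$, so they add the wavenumbers of their
arguments. Their output has zero mean. Since $F$ derives from the real
action \eqref{action}, the forms
\begin{equation}\label{sym}
\int\langle F_p(\zeta_1,\dots,\zeta_p)\,\zeta_{p+1}\rangle\,dt
\end{equation}
commute with complex conjugation, and are symmetric in all their
arguments if one of them vanishes near the ends of $I$.

For the lower layer, the first terms of the expansion of the
Dirichlet--Neumann operator are \cite{CS}, with $D=-i\dx$,
\begin{gather*}
G^{(0)}=D\tanh(d_2D),\qquad G^{(1)}=D\zeta D-G^{(0)}\zeta G^{(0)},\\
G^{(2)}=G^{(0)}\zeta G^{(0)}\zeta G^{(0)}
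-\tfrac12\big(D^2\zeta^2G^{(0)}+G^{(0)}\zeta^2D^2\big).
\end{gather*}
For the upper layer, replace $(d_2,\zeta)$ by $(d_1,-\zeta)$. With
$v=D_\alpha\zeta$ and $\psi=(G^{(0)})^{-1}v$ in layer $\alpha$, the
cubic and quartic parts of the action are then
\begin{align}
S_3&=\sum_\alpha\frac{s_\alpha\rho_\alpha}2\int\!\sum_{l_1+l_2+l_3=0}
\big(1+\coth(l_2d_\alpha)\coth(l_3d_\alpha)\big)
\zeta_{l_1}v_{l_2}v_{l_3}\,dt,\label{S3}\\
S_4&=\sum_\alpha\frac{\rho_\alpha}2\int\big\langle
G^{(1)}\psi\;(G^{(0)})^{-1}G^{(1)}\psi-\psi\,G^{(2)}\psi\big\rangle\,dt .
\label{S4}
\end{align}

\subsection{The Shear}

Let $J$ be a large integer; all the statements below hold for $J$ large
enough. The \emph{stages} are consecutive intervals
$I_n=[t_n,t_{n+1}]$, $n\in\mathbb Z$. The stage $I_n$ has \emph{level}
$j=J+|n|$ and length $j^{-2}$. The stages fill an interval $(0,T_J)$,
with $T_J\leq C/J$. To a stage of level $j$ we attach the numbers
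$$
K=2^{j^2},\qquad A=\exp(-j^{5/2}),\qquad Q=2^{6j}+\tfrac12 ,
$$
which are the wavenumber and the amplitude of its pulses, and the scale
of the wells that trap them.

The letters $M$ and $\Lambda$ stand for bounds of the form
$\exp(Cj^{3/2})$ and $\exp(Cj^{9/4})$, where $C$ may change from line to
line. A quantity is \emph{negligible} if it is $O(\exp(-c2^{j/2}))$. For
every fixed $\delta>0$,
$$
2^j,\,Q\leq M\ll K^\delta,\qquad K,\,m(3K)\leq\Lambda\ll A^{-\delta},
$$
and negligible quantities are smaller than any power of $A$. \emph{From
one stage to the next, $K$ and $A$ change by a factor at most $M$.}

In each stage, choose $2^j$ intervals $Z$ of length
$\tau=2^{-j}j^{-2}/20$, such that the intervals $5Z$ are disjoint and
lie in the middle third of the stage. We call them \emph{zones}, label
them by $k=k(Z)\in\{1,\dots,2^j\}$, and denote their centers by $t_Z$.
The \emph{barrier} at $t_n$ is the interval
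$|t-t_n|\leq1/(20j^2)$, with $j=J+|n|$.

Fix a smooth even function $v_*\geq0$ of integral one, supported in
$[-r_*,r_*]$. Let $e(p)<0$ be the lowest eigenvalue of
$-\partial_s^2-pv_*$ on $\R$. One has $e(1)\geq-1/4$, and
$e(3)\to-9/4$ as $r_*\to0$; we fix $r_*\leq1/4$ so that $e(3)\leq-2$. In
each stage, set $q=Q$ outside the zones and
\begin{equation}\label{q}
q(t)=Q\big[1-p\,v_*(s-R)-p\,v_*(s+R)\big],\qquad
s=\sqrt Q\,(t-t_Z),\quad t\in Z .
\end{equation}
Each zone thus contains two \emph{wells}, and has its own parameters
$p\in[1,3]$ and $R\in[R_0,j^{5/4}]$, where $R_0$ is a large constant.

We use two cutoff functions on $I_n$, with values in $[0,1]$ and
derivatives of order $a$ bounded by $C_a\tau^{-a}$. The function
$\eta_n$ vanishes near the ends of $I_n$ and equals $1$ outside the
barriers. The function $\chi_n$ vanishes on the zones and equals $1$
outside the intervals $3Z$. Let $\chi_*(s)=\exp(-1/(1-s^2))$ for $|s|<1$
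and $\chi_*(s)=0$ otherwise. The shear $w>0$ is defined on $I_n$ by
\begin{equation}\label{w}
\begin{gathered}
w^2=\eta_n\frac{\omega_K^2+q}{\kappa_K^2}+\sigma\chi,\\
\chi=K^{-3}\eta_n\chi_n
+\sum_{n'\in\mathbb Z}e^{-\sqrt{j'}}\chi_*\big(10j'^2(t-t_{n'})\big),
\end{gathered}
\end{equation}
where $j'=J+|n'|$, and $\sigma\in[1,2]$ is one more parameter. The
following properties will be used repeatedly.
\begin{itemize}
\item On a zone, $\chi=0$ and $V_K=q$. In particular, $w$ does not
depend on $\sigma$ there.
\item Outside the intervals $3Z$, one has $\chi\geq K^{-3}$. On the
barriers, $\chi\geq ce^{-\sqrt j}$.
\item On the whole stage,
$c/K\leq(\omega_K^2+q)/\kappa_K^2\leq w^2\leq Ce^{-\sqrt j}$.
\end{itemize}
The last property and \eqref{lin} imply that, on the whole stage,
\begin{align}
V_l&\geq q+l-K+O(K^{-1/3})&&\mbox{if }|l-K|\leq K^{1/4},\label{near}\\
V_l&\geq l^2/K^2&&\mbox{if }l>K+K^{1/4},\label{far}
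\end{align}
with equality in \eqref{near} on the zones.

\begin{lemma}\label{lw}
Extended by zero outside $(0,T_J)$, the function $w$ belongs to
$C^\infty(\R)$. It tends to $0$ in $C^\infty(\R)$ as $J\to\infty$,
uniformly with respect to all the parameters.
\end{lemma}

\begin{proof}
We claim that $|\dt^a(w^2)|\leq C_{a,\delta}(w^2)^{1-\delta}$ for all
$a\geq1$ and $\delta\in(0,1)$. For the sum in \eqref{w}, this follows
from $|\chi_*^{(a)}|\leq C_{a,\delta}\chi_*^{1-\delta}$ and
$j^{2a}\leq C_{a,\delta}e^{\delta\sqrt j}$. The derivatives of the other
terms are at most $C_a2^{C_aj}/K$, while $w^2\geq c/K$. This proves the
claim. The chain rule, with $\delta=1/(4a)$, now gives
$|\dt^aw|\leq C_aw^{1/2}\leq C_ae^{-\sqrt j/4}$.
\end{proof}

\subsection{The Pulses}

We first recall the elementary properties of the double well
$-\partial_s^2-pv_*(s-R)-pv_*(s+R)$. Its lowest even and odd
eigenfunctions are the Neumann and Dirichlet ground states on
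$(0,\infty)$. If $R_0$ is large, then, uniformly for $p\in[\frac12,4]$
and $R\geq R_0$, the corresponding eigenvalues satisfy
\begin{equation}\label{dw}
e_+<e_-,\qquad|e_\pm-e(p)|\leq Ce^{-cR}\leq\tfrac14 .
\end{equation}
The normalized eigenfunctions depend continuously on $(p,R)$. They are
positive for $s>0$ and at least $c$ for $|s-R|\leq r_*$. They are
bounded, and decay exponentially for $|s|>R+r_*$, together with their
derivatives.

Fix a zone $Z$ with label $k$, and take $t_Z$ as the origin of time. The
potentials $V_K$ and $V_{K+k}$, extended from $Z$ to $\R$ by constants,
are rescaled double wells plus constants. Let $E_0$ be the lowest
\emph{odd} eigenvalue of $-\dt^2+V_K$, and $E_1$ the lowest \emph{even}
eigenvalue of $-\dt^2+V_{K+k}$. By \eqref{near},
\begin{equation}\label{E}
E_0=Q(1+e_-),\qquad E_1=Q(1+e_+)+k+O(K^{-1/3}).
\end{equation}
Multiply the two eigenfunctions by a nonnegative even cutoff, equal to
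$1$ on $\frac14Z$ and supported in $\frac12Z$, and normalize them in
$L^2$. This gives real orthonormal functions $\vp_0$ (odd) and $\vp_1$
(even), bounded by $M$ in $C^3$. Since $\tau\sqrt Q\geq2^j$, up to
negligible errors,
\begin{equation}\label{eig}
H_K\vp_0=E_0\vp_0,\qquad H_{K+k}\vp_1=E_1\vp_1 .
\end{equation}
We call $\vp_0e_K$ the \emph{pulse} and $\vp_1e_{K+k}$ its
\emph{sideband}.

Their second harmonics $h_0,h_1$ are compactly supported in the interior
of $Z$ and satisfy, up to negligible errors,
\begin{equation}\label{harm}
\begin{split}
L(h_0e_{2K})&=-F_2(\vp_0e_K,\vp_0e_K),\\
L(h_1e_{2K+k})&=-2F_2(\vp_0e_K,\vp_1e_{K+k}).
\end{split}
\end{equation}
To obtain them, solve these equations on $Z$ with Dirichlet conditions,
and multiply by a cutoff equal to $1$ on $\frac34Z$. As
$V_{2K},V_{2K+k}\geq K$ on $Z$, the maximum principle shows that the
error is negligible and that $h_0,h_1$ are bounded by $\Lambda$ in
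$C^2$. (Here and below, $\beta_l$ is removed from $H_l$ by conjugating
with $\exp(i\beta_l\int w)$.) Set
\begin{align*}
c_0&=-2(L_{2K}h_0,h_0)
+3\big(F_3(\vp_0e_K,\vp_0e_K,\vp_0e_{-K})_K,\vp_0\big),\\
c_1&=-(L_{2K+k}h_1,h_1)
+6\big(F_3(\vp_0e_K,\vp_0e_{-K},\vp_1e_{K+k})_{K+k},\vp_1\big).
\end{align*}
These numbers are $O(\Lambda)$, and they are real by \eqref{sym}.
Finally, let
\begin{equation}\label{lam}
f_*=(\vp_0\vp_1)',\qquad\vartheta=\int f_*\cos(\omega_kt)\,dt,\qquad
\lambda=(\mathcal Gf_*,f_*),
\end{equation}
where
$\mathcal Gf(t)=-\omega_k^{-1}\int_{-\infty}^t\sin(\omega_k(t-s))f(s)\,ds$
is the forward inverse of $-\dt^2-\omega_k^2$.

\begin{lemma}\label{lc}
i. One has $c_0\leq-1$, $\;M^{-1}\leq\vartheta\leq M$ and
$1\leq\lambda\leq M$.\\
ii. There are a number $\Gamma\in[cK^{1/2},CK^{1/2}]$ and a function
$f$, supported in $\frac12Z$, such that $|f-f_*|\leq MK^{-1/2}$ and, for
all $u\in C^2(Z)$,
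\begin{align}
2\big(F_2(\vp_0e_K,ue_k)_{K+k},\vp_1\big)&=i\Gamma(u,f),\label{cp1}\\
2F_2(\vp_0e_{-K},\vp_1e_{K+k})&=-i\Gamma fe_k .\label{cp2}
\end{align}
\end{lemma}

\begin{proof}
i. The first term of $c_0$ is nonpositive, and the second one is
$2S_4(\zeta)$ for $\zeta=2\vp_0\cos Kx$. In \eqref{S4}, we have
$v_K=\vp_0'+iKU_\alpha\vp_0$. The function $G^{(1)}\psi$ is negligible,
and up to a negligible error
$$
\langle\psi\,G^{(2)}\psi\rangle
=\langle\zeta v\;G^{(0)}(\zeta v)\rangle-K\langle(\zeta v)^2\rangle
=2K\big(K^2U_\alpha^2\vp_0^4-\vp_0^2\vp_0'^2\big).
$$
On $Z$, one has $K^2\sum\rho_\alpha U_\alpha^2=\rho_1\rho_2K^2w^2=K+O(M)$.
Hence $S_4=-K^2\int\vp_0^4+O(MK)$. Since $\int\vp_0^4\geq1$, it follows
that $c_0\leq-1$.

The function $y=\vp_0\vp_1$ is odd. It is nonnegative for $t>0$, and at
least $c\sqrt Q$ on the right-hand well. Also, $c\leq\omega_k\ll1/\tau$.
Integration by parts gives
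\begin{gather*}
\vartheta=\omega_k\int y\sin(\omega_kt)\,dt\geq cQ^{-1/2},\\
\lambda=\|y\|^2-\omega_k\iint_{s<t}\sin(\omega_k(t-s))\,y(s)y(t)\,ds\,dt
\geq\tfrac12\|y\|^2\geq c\sqrt Q .
\end{gather*}
The upper bounds are clear.

ii. The left-hand side of \eqref{cp1} is the part of $S_3$ that is
linear in each of $\vp_0e_K$, $ue_k$ and $\vp_1e_{-K-k}$. Put
$\gamma_\alpha=\coth(kd_\alpha)$. By \eqref{S3}, up to terms with
negligible coefficients, this part equals
\begin{multline*}
\sum_\alpha s_\alpha\rho_\alpha\int\Big[
(1+\gamma_\alpha)\vp_1(\vp_0'+iKU_\alpha\vp_0)\\
+(1-\gamma_\alpha)\vp_0\big(\vp_1'-i(K+k)U_\alpha\vp_1\big)\Big]
(u'+ikU_\alpha u)\,dt .
\end{multline*}
In $C^1(Z)$, we have $w=(\omega_K/\kappa_K)(1+O(M/K))$. The above
expression is therefore $-i\Gamma\int\vp_0\vp_1u'$, with
$$
\Gamma=2\rho_1\rho_2(\gamma_1+\gamma_2)K\omega_K/\kappa_K,
$$
plus integrals of $u$ and $u'$ against functions that are supported in
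$\frac12Z$ and $O(M)$ in $C^1$. An integration by parts gives
\eqref{cp1}. Taking complex conjugates and using \eqref{sym} gives
\eqref{cp2}.
\end{proof}

The two parameters of the zone are now fixed. The first condition below
balances the self-interaction of a pulse of amplitude $A$. The second
one will turn this pulse into a mirror for the mode $k$.

\begin{proposition}\label{ptune}
In every zone, $(p,R)$ can be chosen so that
\begin{equation}\label{tune}
\mu_KE_0+c_0A^2=0,\qquad
\mu_{K+k}E_1+c_1A^2=\Delta:=\frac{\Gamma^2\lambda}{\mu_k}A^2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{E}, these equations are equivalent to
$$
Q(1+e_-)+O(\Lambda A^2)=0,\qquad Q(e_--e_+)-k+O(K^{-1/3})=0,
$$
and all the terms are continuous in $(p,R)$. By \eqref{dw}, the first
left-hand side is positive for $p=1$ and negative for $p=3$. The second
one is positive for $R=R_0$, since $e_--e_+\geq c$ there and
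$Q\gg2^j\geq k$. It is negative for $R=j^{5/4}$, since
$Qe^{-cj^{5/4}}\ll1\leq k$. The Poincar\'e--Miranda theorem provides a
solution.
\end{proof}

\section{The Linearized Problem}\label{s3}

For $l\geq1$, let $\Pi_l$ be the orthogonal projection onto the span of
the functions $\vp_0$ of the zones with $K=l$, and of the functions
$\vp_1$ of the zones with $K+k=l$. It will be seen in Section \ref{s4}
that, once the sidebands are eliminated, the mode $l$ is governed by
\begin{equation}\label{Ht}
\widetilde H_lu=H_lu+\Pi_lu-\sum_{Z:\;k(Z)=l}\frac1\lambda(u,f)f .
\end{equation}
The sum has one term in each stage with $2^j\geq l$. The key point of
the paper is that $\widetilde H_l$, unlike $H_l$, has a right inverse
which preserves flatness at both ends of $(0,T_J)$.

\begin{proposition}\label{plin}
There are $\sigma\in[1,2]$ and linear operators $\mathcal R_l$,
$l\geq1$, with the following property. Let $\phi$ be continuous on
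$(0,T_J)$, with $|\phi|\leq A^{21/8}$ on each stage. Then
$u=\mathcal R_l\phi$ is of class $C^2$, solves $\widetilde H_lu=\phi$,
and satisfies
$$
l^2|u|+l|u'|+|u''|\leq K^CA^{21/8}\quad\mbox{on each stage},
$$
where $C$ does not depend on $l$, $n$ or $J$.
\end{proposition}

\begin{proof}
We remove $\beta_l$ by conjugation. Up to irrelevant constant phases,
this changes the functions that span the range of $\Pi_l$ by a
negligible amount, and it preserves the bound $|f-f_*|\leq MK^{-1/2}$.

A stage is called \emph{low} for the mode $l$ if $l\leq2^j$, and
\emph{high} otherwise. The \emph{nodes} of $l$ are the end points of the
high stages, together with the center of the zone labelled $l$ in each
low stage. The intervals between consecutive nodes are the \emph{cells}.
A \emph{high cell} is a high stage. Any other cell is \emph{low}: it
lies in at most two low stages, it contains half of a barrier, and
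$\Pi_l$ vanishes on it. The proof has five steps.

\medskip\noindent
{\bf Step 1.} \emph{Absence of resonances in the cells.} We claim that
$\sigma$ can be chosen so that, for all $l$ and all cells, the operator
$-\dt^2+V_l+\Pi_l$ with Dirichlet conditions has an inverse in $L^2$, of
norm at most $K^C$ on a high cell and at most $M$ on a low cell. Since
$Q\in\mathbb Z+\frac12$, there are three cases.

(a) \emph{High cells with $l\geq K-Q+\frac12$.} Here every $\sigma$ will
do. If $l>K+K^{1/4}$, use \eqref{far}. Otherwise \eqref{near} applies.
For $u(0)=0$ and $p\leq3$, one has
$p\int v_*|u|^2\leq3r_*\int_{-r_*}^{r_*}|u'|^2$. On the functions that
vanish at the centers of the $2^{j+1}$ wells, the quadratic form of
$-\dt^2+V_l$ is thus at least $(Q+l-K-\frac18)\|u\|^2$. By the min-max
principle, at most $2^{j+1}$ eigenvalues lie below $Q+l-K-\frac18$.

On the other hand, the stage contains $2^{j+1}$ orthonormal functions
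$\vp_0,\vp_1$. By \eqref{near}, \eqref{eig} and \eqref{tune}, they are
eigenfunctions up to $O(K^{-1/3})$, with the integer eigenvalues $l-K$
and $l-K-k$. A self-adjoint perturbation of norm at most $MK^{-1/3}$
makes them exact eigenfunctions. By the above count, the rest of the
spectrum of the perturbed operator lies above
$Q+l-K-\frac14\geq\frac14$. Adding $\Pi_l$ moves the eigenvalues equal
to $0$, and only these, to $1$. The spectrum of $-\dt^2+V_l+\Pi_l$
therefore avoids $(-\frac15,\frac15)$.

In the two remaining cases, $\Pi_l$ vanishes on the cell. The
eigenvalues $E(\sigma)$ are simple, and
$$
E'(\sigma)=\kappa_l^2\int\chi u^2\geq0
$$
if $u$ is a real normalized eigenfunction. We bound $E'$ from below when
$|E|\leq\frac18$.

(b) \emph{High cells with $l\leq K-Q-\frac12$.} Let $\nu$ be the $L^2$
norm of $u$ outside the intervals $3Z$, so that $E'\geq cK^{-3}\nu^2$.
On $5Z$,
$$
V_l-E=-\Omega^2-W+O(K^{-1}),\qquad
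\Omega^2=E+\omega_l^2-\kappa_l^2(\omega_K^2+Q)/\kappa_K^2 ,
$$
where $0\leq W\leq CQ$ is supported in the two wells, whose length is at
most $Q^{-1/2}$. Up to a negligible error,
$\Omega^2-E\geq\frac lK(K-l-Q)\geq\frac38$, and so
$\frac18\leq\Omega^2\leq K$.

The equation on $5Z\setminus3Z$ bounds the Cauchy data of $u$ at the
ends of $3Z$ by $K^C\nu$. On each of the three parts of $3Z$ outside the
wells, $\Omega^2u^2+u'^2$ changes by a bounded factor. On a well, we use
Duhamel's formula with the kernel
$|\sin(\Omega(t-s))|/\Omega\leq Q^{-1/2}$. Since $Q^{-1/2}\int W\leq C$,
Gronwall's lemma shows that the Cauchy data grow by a factor at most
$K^C$. Thus $|u|\leq K^C\nu$ on every interval $3Z$. As $\|u\|=1$, we
find $\nu\geq K^{-C}$, and so $E'\geq K^{-C}$.

(c) \emph{Low cells.} Here $l\leq M$ and $w^2=\sigma\chi+O(M/K)$, so
that
$$
\|u''+(\omega_l^2+E)u\|\leq M(\sqrt{E'}+K^{-1}).
$$
On a half barrier contained in the cell, the $L^2$ norm of $u$ is at
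most $M\sqrt{E'}$. The Cauchy data of $u$ are therefore at most
$M(\sqrt{E'}+K^{-1})$ there, and Duhamel's formula extends this bound to
the cell. As $\|u\|=1$, we find $E'\geq M^{-1}$.

Since $V_l\geq-l$, at most $C\sqrt l$ branches of eigenvalues meet
$[-\frac18,\frac18]$. Each stage gives rise to at most $K$ operators in
case (b), and at most $M$ in case (c). The set of $\sigma$ for which one
of them has an eigenvalue in $(-\delta,\delta)$ thus has measure at most
$K^C\delta$, respectively $M\delta$. Choose $\delta=K^{-C'}$,
respectively $\delta=\exp(-C'j^{3/2})$, so that these measures are at
most $2^{-j}$. Their sum over all stages is less than $1$, and the claim
follows.

\medskip\noindent
{\bf Step 2.} \emph{The Dirichlet problem in a cell.} Given boundary
values $y_1,y_2$, the equation $(-\dt^2+V_l+\Pi_l)\tilde u=\phi$ has a
unique solution in the cell, and
\begin{equation}\label{cell}
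l^2|\tilde u|+l|\tilde u'|+|\tilde u''|
\leq\mathcal N\big(\sup|\phi|+l^2|y_1|+l^2|y_2|\big),
\end{equation}
with $\mathcal N=K^C$ on a high cell and $\mathcal N=M$ on a low cell.
Indeed, if $l>K+K^{1/4}$, the bound on $\tilde u$ follows from
\eqref{far} and the maximum principle. The bound on $\tilde u''$ follows
from $|V_l|\leq Cl^2$, and that on $\tilde u'$ by interpolation. In the
other cases $l\leq\mathcal N$, and it is enough to subtract an affine
function, and to use Step 1 and the equation.

Let $y$ be the family of the boundary values in all the cells. We now
write the conditions at the nodes as a linear system for $y$. At a given
node, $y^*$ denotes the largest modulus of the boundary values of the
two adjacent cells, and $\phi^*$ the supremum of $|\phi|$ on these
cells.

\medskip\noindent
{\bf Step 3.} \emph{Nodes at the center of a barrier.} At such a node,
$l>2^{j-1}$, and so $V_l\geq cl^2e^{-\sqrt j}$ on the barrier. Solve
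$(-\dt^2+V_l)v=\phi$ on the barrier, with $v=\tilde u$ at its two ends.
We require that both boundary values $y_\pm$ at the node be equal to the
value of $v$ there. By uniqueness on each half of the barrier, this
implies $\tilde u=v$, so that the equation holds across the node. By the
maximum principle, the boundary values of $v$ affect its value at the
node only through a factor $2\exp(-cle^{-\sqrt j/2}j^{-2})$, which is
negligible. In view of \eqref{cell}, our requirement has the form
\begin{equation}\label{node}
y_\pm=O(MK^{-1/2})\,y^*+O(M)\,l^{-2}\phi^*,
\end{equation}
where the right-hand side stands for a linear function of $(y,\phi)$
with the indicated bound.

\medskip\noindent
{\bf Step 4.} \emph{Nodes at the center of a zone: the mirror.} Take the
node as the origin, and write $\epsilon$ for $MK^{-1/2}$. On the zone,
$V_l=-\omega_l^2+O(\epsilon)$. Let $\mathcal G_V$ be the forward inverse
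of $-\dt^2+V_l$ there. Let $\mathsf c$ and $\mathsf s$ be the
homogeneous solutions with Cauchy data $(1,0)$ and $(0,1)$ at the
origin. Since $f_*$ is even, \eqref{lam} gives
\begin{equation}\label{mom}
\int\mathsf cf=\vartheta+O(\epsilon),\qquad
\int\mathsf sf=O(\epsilon),\qquad
(\mathcal G_Vf,f)=\lambda+O(\epsilon).
\end{equation}
Let $\mathcal E$ solve $(-\dt^2+V_l)\mathcal E=f$ on each side of the
origin, and vanish outside $\frac12Z$. Testing against $\mathsf c$ and
$\mathsf s$ gives its jumps at the origin, namely
$[\mathcal E']=\int\mathsf cf$ and $[\mathcal E]=-\int\mathsf sf$. We
set
$$
u=\tilde u+\xi\mathcal E,\qquad\xi=-[\tilde u']/[\mathcal E'] ,
$$
so that $u'$ has no jump. Both adjacent cells are low. By \eqref{cell}
and Lemma \ref{lc},
\begin{equation}\label{xi}
|\tilde u'(0^\pm)|+|\xi|\leq M(y^*+\phi^*).
\end{equation}
The function $u$ solves $\widetilde H_lu=\phi$ on the zone if
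\begin{equation}\label{two}
y_+=y_--\xi[\mathcal E]\qquad\mbox{and}\qquad(u,f)=\lambda\xi .
\end{equation}
When the first condition holds, $u=u_-+\xi\mathcal G_Vf$, where $u_-$
solves $(-\dt^2+V_l)u_-=\phi$ on the whole zone and equals $\tilde u$
for $t<0$. The second condition then reads
$$
(u_-,f)=\big(\lambda-(\mathcal G_Vf,f)\big)\xi .
$$
Now $u_-=y_-\mathsf c+\tilde u'(0^-)\mathsf s+O(\phi^*)$, so by
\eqref{mom} this condition becomes
$$
(\vartheta+O(\epsilon))\,y_-
=O(\epsilon)\,\xi+O(\epsilon)\,\tilde u'(0^-)+O(M)\,\phi^* .
$$
The coefficient of $\xi$ is small because of the choice of $\lambda$ in
\eqref{lam}. Using \eqref{xi}, $\vartheta\geq M^{-1}$ and $l\leq M$, we
conclude that \eqref{two} also has the form \eqref{node}.

\medskip\noindent
{\bf Step 5.} \emph{Conclusion.} Consider the system \eqref{node} in the
space of families $y$ with norm $\sup l^2|y|/(KA^{21/8})$. The weight
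changes by a factor at most $M$ between consecutive nodes. The operator
acting on $y$ in \eqref{node} therefore has norm at most
$\sup_{j\geq J}MK^{-1/2}\leq\frac12$, and the source has norm at most
$1$. The Neumann series gives a solution of norm at most $2$, which is
linear in $\phi$. The estimates \eqref{cell} and \eqref{xi} complete the
proof.
\end{proof}

\section{The Nonlinear Problem}\label{s4}

The shear is now fixed by Propositions \ref{ptune} and \ref{plin}. We
first solve \eqref{F} up to one real equation per zone, for arbitrary
phases of the pulses. The phases are chosen afterwards.

\subsection{Reduction to the Phases}

Let $\theta=(\theta_Z)$ be a family of elements of $\T$. The unknowns
are a real function $r(t,x)$, of class $C^2$ on $(0,T_J)\times\T$ and
with zero mean in $x$, and two numbers $\varrho\in\R$ and
$\tilde b\in\mathbb C$ for each zone. They form a Banach space
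$\mathcal X$ for the norm
$$
\max\Big\{\sup_nA^{-5/2}|r|_{X(I_n)},\;\sup_ZA^{-3/8}|\varrho|,\;
\sup_ZA^{-7/4}|\tilde b|\Big\}.
$$
We look for the interface in the form
\begin{equation}\label{ans}
\zeta=r+2\re\sum_Z\big(a\vp_0e_K+b\vp_1e_{K+k}
+a^2h_0e_{2K}+ab\,h_1e_{2K+k}\big),
\end{equation}
where, in each zone,
\begin{equation}\label{ab}
a=Ae^{i\theta_Z}(1+\varrho),\qquad
b=-\frac{i\Gamma a}\Delta(r_k,f)+\tilde b .
\end{equation}
Since $\Delta\geq A^2$, we have $|b|\leq\Lambda A^{3/2}$ on the ball of
radius $2$ in $\mathcal X$. The equations to be solved are
\begin{equation}\label{sys}
\left\{
\begin{aligned}
\mathcal F_l&:=(1-\Pi_l)F(\zeta)_l+\mu_l\Pi_lr_l=0&&(l\geq1),\\
\mathcal F^a_Z&:=\re\big[e^{-i\theta_Z}(F(\zeta)_K,\vp_0)\big]=0,\\
\mathcal F^b_Z&:=(F(\zeta)_{K+k},\vp_1)+\bar a\,(F(\zeta)_{2K+k},h_1)=0 .
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{lexp}
On the ball of radius $2$ in $\mathcal X$, uniformly in $\theta$,
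\begin{align*}
\mathcal F_l&=\mu_l\widetilde H_lr_l+N_l,\qquad
\sum_{l\geq1}m(l)\,l\sup_{I_n}|N_l|\leq\Lambda A^{11/4},\\
\mathcal F^a_Z&=2c_0A^3\varrho+O(\Lambda A^{7/2}),\\
\mathcal F^b_Z&=\Delta\tilde b+O(\Lambda A^{31/8}).
\end{align*}
The differentials of the remainders on $\mathcal X$ obey the same
bounds.
\end{lemma}

\begin{proof}
In $X(I_n)$, the terms of \eqref{ans} with coefficients $a$, $b$, $a^2$,
$ab$ and the term $r$ have sizes
$$
\Lambda A,\quad\Lambda A^{3/2},\quad\Lambda A^2,\quad
\Lambda A^{5/2},\quad\Lambda A^{5/2},
$$
respectively. We expand $F$ by Proposition \ref{pan}. Different zones do
not interact, since $F$ is local in time. By \eqref{eig} and
\eqref{tune}, $L_K\vp_0$ and $L_{K+k}\vp_1$ are $O(\Lambda A^2)$. As
$L_l$ is symmetric, it follows that $\Pi_lL_lr_l=O(\Lambda A^{9/2})$.

\emph{First equation.} The only nonlinear terms that are not
$O(\Lambda A^3)$ come from the interaction of a pulse with itself or
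with its sideband. Those of wavenumbers $\pm2K$ and $\pm(2K+k)$ are
cancelled by \eqref{harm}, and $F$ has no zero mode. By \eqref{cp2},
$$
F(\zeta)=Lr+2\re\sum_Z(-i\Gamma\bar ab\,fe_k)+O(\Lambda A^3)
\quad\mbox{in }Y(I_n).
$$
By \eqref{ab} and the definition of $\Delta$,
$$
-i\Gamma\bar ab=-\frac{\mu_k}\lambda(1+\varrho)^2(r_k,f)
-i\Gamma\bar a\tilde b
=-\frac{\mu_k}\lambda(r_k,f)+O(\Lambda A^{11/4}).
$$
Since $\Pi_kf=0$, the first formula follows.

\emph{Second equation.} The terms of wavenumber $K$ that are not
$O(\Lambda A^{7/2})$ involve only the pulse and its harmonic $h_0$. By
\eqref{sym} and \eqref{harm}, they give
$$
(F(\zeta)_K,\vp_0)=(\mu_KE_0+c_0|a|^2)\,a+O(\Lambda A^{7/2}).
$$
It remains to use \eqref{tune} and $\varrho^2=O(A^{3/4})$.

\emph{Third equation.} Up to $O(\Lambda A^4)$, there are four nonlinear
terms of wavenumber $K+k$. One is the cubic term in $|a|^2b$. One
couples the pulse with $r_ke_k$. The other two couple the conjugate of
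the pulse with $ab\,h_1e_{2K+k}$ and with $r_{2K+k}e_{2K+k}$. By
\eqref{sym}, \eqref{harm} and \eqref{cp1},
\begin{multline*}
(F(\zeta)_{K+k},\vp_1)=(\mu_{K+k}E_1+c_1|a|^2)\,b+i\Gamma a(r_k,f)\\
-\bar a\,(r_{2K+k},L_{2K+k}h_1)+O(\Lambda A^4).
\end{multline*}
We saw above that $F(\zeta)_{2K+k}=L_{2K+k}r_{2K+k}+O(\Lambda A^3)$, so
the terms in $r_{2K+k}$ cancel in $\mathcal F^b_Z$. By \eqref{tune} and
\eqref{ab},
$$
\mathcal F^b_Z=\Delta\tilde b+c_1(|a|^2-A^2)\,b+O(\Lambda A^4),
$$
and the middle term is $O(\Lambda A^{2+3/8+3/2})$.

Finally, each remainder is a normally convergent sum of multilinear
terms in the unknowns and their conjugates, and these terms were
estimated by the sizes of their factors. The same estimates therefore
apply to the differentials.
\end{proof}

\begin{proposition}\label{pred}
For every $\theta$, the system \eqref{sys} has a solution in the unit
ball of $\mathcal X$. This solution is continuous in $\theta$ for the
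product topology, and differentiable with respect to each $\theta_Z$.
The corresponding function $\zeta=\zeta_\theta$ satisfies
\begin{equation}\label{red}
F(\zeta)=2\re\sum_Zi\,\alpha_Ze^{i\theta_Z}\vp_0e_K,\qquad
(\zeta_K,\vp_0)=a\quad\mbox{in each zone},
\end{equation}
for some real numbers $\alpha_Z$.
\end{proposition}

\begin{proof}
Let $N^a$ and $N^b$ be the last two remainders in Lemma \ref{lexp}. It
is enough to find a fixed point of the map
$$
r_l\mapsto-\mathcal R_l(N_l/\mu_l),\qquad
\varrho\mapsto-\frac{N^a}{2c_0A^3},\qquad
\tilde b\mapsto-\frac{N^b}\Delta,
$$
the negative modes of $r$ being defined by conjugation. Since
$1/\mu_l\leq l$,
\begin{equation}\label{sum}
\sum_{l\geq1}m(l)\sup_n\Big(A^{-21/8}\sup_{I_n}|N_l/\mu_l|\Big)
\leq\sum_n\Lambda A^{1/8}\leq1 .
\end{equation}
By Proposition \ref{plin}, the new function $r$ satisfies
$|r|_{X(I_n)}\leq\Lambda A^{21/8}$. The new values of $\varrho$ and
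$\tilde b$ are $O(\Lambda A^{1/2})$ and $O(\Lambda A^{15/8})$. Each
component thus gains a factor $\Lambda A^{1/8}$ over its weight in
$\mathcal X$, and the same is true of the differential. The map is a
contraction of the unit ball.

The map is continuously differentiable in the unknowns and in each
$\theta_Z$, so the fixed point is differentiable in $\theta_Z$. For
fixed unknowns, the remainders in a stage depend only on the finitely
many phases of that stage. The stages with large $|n|$ make a uniformly
small contribution to the map, by the above bounds and the convergence
of the series in \eqref{sum}. The map, and hence its fixed point, is
therefore continuous for the product topology.

Applying $\Pi_l$ and $1-\Pi_l$ to $\mathcal F_l=0$ shows that
$\Pi_lr_l=0$ and that $F(\zeta)_l$ belongs to the range of $\Pi_l$. The
first fact gives $(\zeta_K,\vp_0)=a$. The second one shows that
$F(\zeta)$ is a combination of pulses, sidebands and their conjugates.
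In particular, $F(\zeta)_{2K+k}=0$ on $Z$, and so $\mathcal F^b_Z=0$
removes the sideband. Finally, $\mathcal F^a_Z=0$ gives the form
\eqref{red}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

{\bf Step 1.} \emph{Choice of the phases.} Let
$\Sigma(\theta)=S(\zeta_\theta)$, the action being taken over $(0,T_J)$.
This function is continuous on a product of circles, which is compact.
It therefore attains its maximum.

Fix a zone $Z$, and denote the derivative with respect to $\theta_Z$ by
a dot. Both $\zeta$ and $\dot\zeta$ tend to zero in $X(I_n)$ as
$|n|\to\infty$, so the variation of the action has no boundary terms. By
\eqref{red},
$$
\dot\Sigma=\int\langle F(\zeta)\dot\zeta\rangle\,dt
=2\re\sum_{Z'}i\,\alpha_{Z'}e^{i\theta_{Z'}}\overline{\dot a_{Z'}}
=2A(1+\varrho_Z)\,\alpha_Z .
$$
The last equality holds because all the $\dot\varrho_{Z'}$ are real. At
a maximum of $\Sigma$, every $\alpha_Z$ thus vanishes, and $F(\zeta)=0$
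on $(0,T_J)$.

\medskip\noindent
{\bf Step 2.} \emph{Regularity.} Extend $\zeta$ by zero to all times.
Since $|\zeta|_{X(I_n)}\leq\Lambda A\to0$ and $m(l)$ grows faster than
any power, $\zeta\in C^2(\R;H^s(\T))$ for all $s$. Moreover, \eqref{F}
holds on $\R$. In this equation, the coefficient of $-\dt^2\zeta$ is the
operator $\rho_1G_1[\zeta]^{-1}+\rho_2G_2[\zeta]^{-1}$. On functions
with zero mean, its inverse is
$$
G_1[\zeta]\,\big(\rho_2G_1[\zeta]+\rho_1G_2[\zeta]\big)^{-1}G_2[\zeta].
$$
The operators $G_\alpha[\zeta]$ are positive on these functions,
elliptic of order one, and depend smoothly on $\zeta$ in Sobolev spaces
(see \cite[Ch.~3 and App.~A]{L2}). Equation \eqref{F} can thus be
written
$$
\dt^2\zeta=\mathcal W(w,w',\zeta,\dt\zeta),\qquad
\mathcal W(w,w',0,0)=0,
$$
where $\mathcal W$ is smooth with values in $H^s$, for every $s$, when
$\zeta$ and $\dt\zeta$ are taken in a sufficiently high Sobolev space.
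Lemma \ref{lw} and an induction give $\zeta\in C^\infty(\R\times\T)$. By
elliptic regularity, the velocity and the pressure are smooth up to the
boundary of each fluid.

\medskip\noindent
{\bf Step 3.} \emph{Conclusion.} Set
$P=\rho_1\rho_2w/(\rho_2-\rho_1)$ and return to the original coordinate.
For $t\notin(0,T_J)$, the functions $P$, $\zeta$ and $\dt\zeta$ vanish,
and so does the velocity. This proves i, since $T_J\leq T$ for $J$
large. In every zone, $(\zeta_K,\vp_0)=a\neq0$, and the zones accumulate
at $t=0$. This proves ii. As $J\to\infty$, $w$ tends to zero in
$C^\infty$, and $\zeta$ and $\dt\zeta$ tend to zero in every $H^s$,
uniformly in time. By the equation of Step 2, so do all the higher time
derivatives of $\zeta$. This proves iii. \qed

\appendix
\section{Proof of Proposition \ref{pan}}\label{app}

We treat the lower layer, with $d=d_2$; the upper one is obtained by
reflection. Let $\mathcal B$ be the Banach algebra of functions of
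$(t,x,y)\in I\times\T\times[-d,0]$ with norm
$$
\sum_lm(l)\sup_{t,y}\big((1+|l|)|u_l|+|\dt u_l|\big),
$$
the functions $u_l$ and $\dt u_l$ being continuous. Let $\mathcal B_0$
be the subalgebra of functions that do not depend on $y$. If
$\zeta\in X(I)$, then $\dx\zeta$ and $v=D_2\zeta$ belong to
$\mathcal B_0$, with norms at most $C|\zeta|_{X(I)}$.

\medskip\noindent
{\bf Step 1.} \emph{The flat strip.} Consider the problem
$$
\operatorname{div}(\nabla\Psi+{\bf h})=0,\qquad
(\nabla\Psi+{\bf h})\cdot{\bf e}_y=
\begin{cases}v&\mbox{at }y=0,\\0&\mbox{at }y=-d,\end{cases}
$$
in its weak form, with $\langle v\rangle=0$. For the mode $l=0$, one has
$\partial_y\Psi_0=-{\bf h}_0\cdot{\bf e}_y$. For $l\neq0$, the solution
is given by the Neumann Green's function
$$
\mathsf N(y,y')=\frac{\cosh(l(\min(y,y')+d))\cosh(l\max(y,y'))}{l\sinh(ld)} .
$$
The kernels $l^2\mathsf N$, $l\partial_y\mathsf N$,
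$l\partial_{y'}\mathsf N$ and
$\partial_y\partial_{y'}\mathsf N-\delta(y-y')$ are bounded by
$C|l|e^{-|l||y-y'|}$. Hence
$$
\sup_y|(\nabla\Psi)_l|\leq C\big(|v_l|+\sup_y|{\bf h}_l|\big).
$$
The solution operator commutes with $\dt$. It is therefore bounded from
$(v,{\bf h})\in\mathcal B_0\times\mathcal B^2$ to
$\nabla\Psi\in\mathcal B^2$.

\medskip\noindent
{\bf Step 2.} \emph{Flattening of the layer.} Set $z=y+\Theta(t,x,y)$,
with $\Theta_l=\zeta_l\sinh(l(y+d))/\sinh(ld)$ for $l\neq0$ and
$\Theta_0=0$. Then $|\nabla\Theta|_{\mathcal B}\leq C|\zeta|_{X(I)}$. In
the new variables, the velocity potential solves the problem of Step 1
with
$$
{\bf h}=\begin{pmatrix}\Theta_y&-\Theta_x\\
-\Theta_x&\dfrac{\Theta_x^2-\Theta_y}{1+\Theta_y}\end{pmatrix}\nabla\Psi .
$$
This matrix is an analytic function of $\zeta\in X(I)$ near $0$, with
entries in $\mathcal B$, and it vanishes at $\zeta=0$. A Neumann series
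shows that $\nabla\Psi\in\mathcal B^2$ is analytic in $\zeta$ on a fixed
ball. So is the trace $\dx\psi_2=\dx\Psi|_{y=0}\in\mathcal B_0$.

\medskip\noindent
{\bf Step 3.} \emph{Conclusion.} The $x$-derivative of \eqref{jump} is a
linear combination of $D_\alpha\dx\psi_\alpha$, of $\dx\zeta$, and of
the $x$-derivatives of analytic functions of $\dx\psi_\alpha$,
$D_\alpha\zeta$ and $\dx\zeta$. Since $\mathcal B_0$ is an algebra, and
$\dt$ and $\dx$ map it boundedly into $\mathcal A(I)$, the map
$\zeta\mapsto\dx F(\zeta)$ is analytic with values in $\mathcal A(I)$.
All the constants are uniform with respect to $I$ and $w$. \qed

\end{document}
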